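\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}
\usepackage[hcentering,vcentering,total={5.9in,8.2in}]{geometry}
\usepackage[colorlinks]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{problem}[theorem]{Problem}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\NS}{\mathbb{S}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\m}{\mathbf{m}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Ex}{\mathcal{E}}
\newcommand{\C}{\operatorname{C}}
\newcommand{\FC}{\operatorname{FC}}
\newcommand{\Cont}{\operatorname{Cont}}
\newcommand{\FCont}{\operatorname{FCont}}
\newcommand{\Diff}{\operatorname{Diff}}
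\newcommand{\Emb}{\operatorname{Emb}}
\newcommand{\CFr}{\operatorname{CFr}}
\newcommand{\Maps}{\operatorname{Maps}}
\newcommand{\rel}{\operatorname{rel}}
\newcommand{\OT}{\operatorname{OT}}

\begin{document}

\title[A finiteness theorem for families of contact structures]{A finiteness theorem for families of contact structures on $3$-manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $M$ be a compact oriented $3$-manifold and let $n\geq 0$. We prove that, over all but finitely many homotopy classes of plane fields, the inclusion of contact structures into plane fields is an isomorphism on homotopy groups up to degree $n$. No overtwisted disk is fixed and nothing is assumed about the Euler class. The case $n=0$ is the homotopy finiteness theorem of Colin, Giroux and Honda. It follows that, in any given range of degrees, the homotopy groups of the contactomorphism group and of the space of overtwisted disks are the formal ones for all but finitely many overtwisted structures on $M$. We also obtain an $h$-principle for Legendrian links with no looseness hypothesis.
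\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

An overtwisted contact structure on a $3$-manifold is determined up to isotopy by its homotopy class as a plane field \cite{El89}. For families, Eliashberg's theorem requires an overtwisted disk common to all the members. This is a real restriction. Chekanov and Vogel \cite{Vogel} found a loop of overtwisted structures on $\NS^3$ that is contractible among plane fields but not among contact structures. Not knowing how often this happens is the main obstacle in the following problem.

\begin{problem}[{\cite[Problem 31]{EN}}]\label{problem}
Describe the contactomorphism group of an overtwisted contact $3$-manifold.
\end{problem}

Fern\'andez \cite{Fernandez} proved that no disk needs to be fixed when the structure is \emph{strongly overtwisted}. On a closed manifold this means that the Euler class violates the Bennequin--Eliashberg inequality on some surface. It excludes every structure with torsion Euler class. There are infinitely many of these on each closed $3$-manifold, and on a rational homology sphere there are no others. For such structures much less is known. Taylor \cite{Taylor} showed that the inclusion of contact structures into plane fields has a homotopy section. Contact mapping class groups have been studied for overtwisted spheres \cite{Vogel} and for complements of unknots in them \cite{FFPS}. These two works analyse families with few parameters, and it is pointed out in \cite{FFPS} that the discretization argument used there does not extend to higher homotopy groups.

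In this article we show that, on every $3$-manifold and in every degree, the $h$-principle without a fixed disk fails in only finitely many homotopy classes of plane fields. So, in any given range of degrees, Problem \ref{problem} reduces to differential topology with finitely many exceptions.

\subsection{Main results}

The manifold $M$ is always compact, connected, oriented and of dimension $3$. Plane fields are co-oriented and contact structures are positive. If $\partial M\neq\emptyset$, we fix a germ of contact structure along $\partial M$ for which $\partial M$ is convex. Plane fields agree with this germ, and diffeomorphisms are the identity near $\partial M$.

\subsubsection{Flexible homotopy classes}

Let $\FC(M)$ be the space of plane fields and $\C(M)$ the subspace of contact structures. For a plane field $\eta$, write $\FC(M;\eta)$ for its path component and put $\C(M;\eta)=\C(M)\cap\FC(M;\eta)$.

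\begin{definition}
The homotopy class of $\eta$ is \emph{$n$-flexible} if the homotopy fiber of the inclusion $\C(M;\eta)\hookrightarrow\FC(M;\eta)$ is $n$-connected. That is, the inclusion is bijective on $\pi_j$ for $j\leq n$ and surjective on $\pi_{n+1}$.
\end{definition}

\begin{theorem}\label{thm:main}
For every $M$ and every $n\geq0$, all but finitely many homotopy classes of plane fields on $M$ are $n$-flexible.
\end{theorem}

\begin{remark}
By \cite{El89}, a class is $0$-flexible exactly when it contains no tight structure. So for $n=0$ Theorem \ref{thm:main} is the theorem of Colin, Giroux and Honda \cite{CGH} that tight structures occupy finitely many homotopy classes. The example of Chekanov and Vogel shows that new exceptions appear for $n=1$. Our exceptional set depends on $n$, and we give no effective bound on its size.
\end{remark}

\begin{remark}
On a closed manifold, the homotopy classes of plane fields in a torsion $\operatorname{Spin}^c$ structure form an infinite sequence indexed by the invariant $d_3$. Theorem \ref{thm:main} says that the connectivity of $\C(M;\eta)\hookrightarrow\FC(M;\eta)$ tends to infinity with $|d_3(\eta)|$.
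\end{remark}

\subsubsection{The contactomorphism group}

A formal contactomorphism of $(M,\xi)$ is a diffeomorphism together with a homotopy, through bundle isomorphisms, from its differential to an isomorphism that preserves $\xi$. These form a group $\FCont(M,\xi)$.

\begin{theorem}\label{thm:cont}
Let $n\geq 0$. For all but finitely many isotopy classes of overtwisted contact structures $\xi$ on $M$, the inclusion
\[ \Cont(M,\xi)\hookrightarrow\FCont(M,\xi) \]
is an isomorphism on $\pi_j$ for every $j\leq n$.
\end{theorem}

For example, the identity component of $\Diff(M)$ is contractible if $M$ is closed and hyperbolic \cite{Gabai}. Hence, with finitely many exceptions,
\[ \pi_j\Cont(M,\xi)\cong\pi_{j+1}\big(\Maps(M,\NS^2),\xi\big),\qquad 1\leq j\leq n, \]
where $\xi$ is identified with its Gauss map. Likewise, by \cite{Hatcher}, the group of contactomorphisms of an overtwisted $\NS^3$ that fix a Darboux ball has $j$-th homotopy group $\pi_{j+4}(\NS^2)$, once $|d_3|$ is large in terms of $j$.

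We describe the proof of Theorem \ref{thm:main}. Using many stabilizations, a formally trivial family can be made standard near a system of Legendrian arcs whose complement is a handlebody. We then undo the stabilizations by means of bypasses. A continuous choice of bypass over the whole family is not needed. It suffices that each member has an overtwisted disk, or many bypasses, in each of $n+1$ disjoint slabs. Local choices can then be made disjoint, and we can argue by induction on the twisting of the arcs. The main work is to show that the members of a generic family which lack this supply lie in finitely many homotopy classes. This rests on a bound for the number of bypasses needed to cross a degenerate disk in a family with any number of parameters (Proposition \ref{prop:crossing}), and on a counting lemma for meanders (Lemma \ref{lem:meander}).

Several ideas are borrowed. The study of families of characteristic foliations is due to Giroux \cite{Gi00}, and was applied to overtwisted spheres by Vogel \cite{Vogel}. Systems of disjoint overtwisted disks come from Taylor \cite{Taylor}. Farias and Fern\'andez \cite{FF} combine stabilization in families with destabilization along bypasses. Our last step, with Legendrian fibrations and Lutz modifications, follows \cite{CGH}.

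\subsection{Applications}

\subsubsection{Overtwisted disks}

Let $\Emb^{\OT}(\D^2,(M,\xi))$ be the space of parametrized overtwisted disks, and let $\CFr(M,\xi)$ be the bundle of oriented bases of $\xi$.

\begin{corollary}\label{cor:disks}
Let $n\geq0$. For all but finitely many isotopy classes of overtwisted structures $\xi$ on $M$, the map $\Emb^{\OT}(\D^2,(M,\xi))\to\CFr(M,\xi)$ given by the derivative at the center is an isomorphism on $\pi_j$ for every $j\leq n$.
\end{corollary}

\subsubsection{Legendrian links}

Let $L\subseteq M$ be a framed link. Let $\mathcal{L}_{\leq}(L,\xi)$ be the space of Legendrian embeddings that, with the contact framing, are isotopic to $L$ with each framing lowered by some integer $\geq0$. Define $\mathcal{FL}_{\leq}(L,\xi)$ in the same way using formal Legendrian embeddings. For a null-homologous knot the condition is an upper bound, as large as we like, on the Thurston--Bennequin number.

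\begin{corollary}\label{cor:legendrian}
Let $L$ be a framed link in a closed manifold $M$ and let $n\geq 0$. For all but finitely many isotopy classes of overtwisted structures $\xi$ on $M$, the inclusion $\mathcal{L}_{\leq}(L,\xi)\hookrightarrow\mathcal{FL}_{\leq}(L,\xi)$ is a bijection on $\pi_j$ for every $j\leq n$ and every base point.
\end{corollary}

Note that one finite exceptional set serves for infinitely many formal Legendrian classes.

\subsection{Outline}

Section \ref{sec:systems} expresses flexibility in terms of systems of overtwisted disks and lists the facts that we need about convex surfaces. Section \ref{sec:disks} treats degenerate disks. Section \ref{sec:arcs} proves a uniform $h$-principle for complements of Legendrian arcs, using a finiteness statement that is established in Section \ref{sec:poor}. Theorems \ref{thm:main} and \ref{thm:cont} are proved in Section \ref{sec:proofs}, and the corollaries in Section \ref{sec:applications}.

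\section{Systems of overtwisted disks}\label{sec:systems}

This Section fixes notation and collects known results. When objects are prescribed near a closed set, the members of a compact family are required to agree on a common neighborhood of it. We use Gray's theorem with parameters throughout.

\subsection{Marked contact structures}

Fix $\eta\in\FC(M)$. A \emph{marking} of a contact structure $\xi$ is a path in $\FC(M)$ from $\eta$ to $\xi$. The space $F(M,\eta)$ of marked contact structures is the homotopy fiber of $\C(M)\hookrightarrow\FC(M)$. Thus $\eta$ is $n$-flexible when $F(M,\eta)$ is $n$-connected.

By an \emph{overtwisted disk} we mean a germ of isocontact embedding of a fixed convex model overtwisted disk into the interior of $M$. The model has a transverse contact vector field. So an overtwisted disk has disjoint overtwisted \emph{translates}, arbitrarily close to it.

\begin{theorem}[Eliashberg \cite{El89}]\label{thm:eliashberg}
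Let $A\subseteq M$ be a non-empty finite union of disjoint disks, each equipped with the germ of an overtwisted disk. Then $\C(M,\rel A)\hookrightarrow\FC(M,\rel A)$ is a weak homotopy equivalence.
\end{theorem}

\subsection{Disk systems}

\begin{definition}
A \emph{disk system} for $\xi$ is a finite set of pairwise disjoint overtwisted disks, with positive weights of sum $1$. In a continuous family the disks and the weights vary continuously, and a disk is discarded when its weight becomes $0$. We write $E(M,\eta)$ for the space of marked contact structures equipped with a disk system.
\end{definition}

For closed manifolds the next statement is contained in \cite[Section 4]{Taylor}. We include a proof that allows boundary.

\begin{proposition}\label{prop:taylor}
The space $E(M,\eta)$ is weakly contractible.
\end{proposition}

\begin{proof}
Consider a family over a compact polyhedron $K$. Cover $K$ by small open sets $U_1,\dots,U_s$, colored with $\dim K+1$ colors so that sets of the same color are disjoint. Over each $U_i$ select one of the disks and take a translate $\Delta_i$ of it, by a small amount that depends only on the color. Move the weights linearly to a partition of unity, so that the $\Delta_i$ become the only disks. The amounts can be fixed before the cover. So, for a fine cover, $\Delta_i$ and the marking near it are almost constant over $U_i$. After a small deformation they are constant wherever $\Delta_i$ has positive weight.

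Choose one more disk $\Delta_0\subseteq M$, disjoint from $\Delta_1,\dots,\Delta_s$, and equip it with a marked overtwisted germ. The sets $\sigma\subseteq\{0,\dots,s\}$ of pairwise disjoint disks form a simplicial complex, which is a cone with vertex $0$. Let $F_\sigma\subseteq F(M,\eta)$ consist of the marked structures having the given germs along the disks of $\sigma$. It is a homotopy fiber of an inclusion as in Theorem \ref{thm:eliashberg}, so it is weakly contractible. Hence the homotopy colimit $\bigcup_\sigma |\sigma|\times F_\sigma$ is weakly contractible. It maps to $E(M,\eta)$, and our family factors through it.
\end{proof}

\begin{corollary}\label{cor:systems}\hfill
\begin{itemize}
\item[(i)] A map $\NS^j\to F(M,\eta)$ is null-homotopic if its contact structures admit a continuous family of disk systems.
\item[(ii)] Suppose that $\eta$ is $n$-flexible and $j\leq n$. For every map $\D^j\to\C(M;\eta)$, every continuous family of disk systems over $\partial\D^j$ extends over $\D^j$.
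\end{itemize}
\end{corollary}

\begin{proof}
Part (i) is immediate. By Gray's theorem $E(M,\eta)\to F(M,\eta)$ is a fibration. If the base is $n$-connected, the fibers are non-empty and $(n-1)$-connected. A family over $\D^j$ can be marked, and (ii) follows.
\end{proof}

\subsection{Convex surfaces}

A leaf of a characteristic foliation is a \emph{connection} if it runs from a singular point to a singular point. It is \emph{retrograde} if it runs from a negative point to a positive one. A \emph{bypass layer} is the slab obtained by attaching one bypass to a convex surface \cite{Ho00}. It is invariant away from the attaching arc, and it is determined up to isotopy by the dividing set and this arc. We also count an invariant slab as a bypass layer. We use the following standard results; see also \cite[Section 1]{CGH}.

\begin{itemize}
\item[(C1)] \cite{El92} In a tight manifold a transverse unknot has self-linking number at most $-1$, and a convex sphere has connected dividing set. Such a sphere bounds a tight ball, unique up to isotopy relative to the boundary. Two tight balls glued along a convex disk with a single dividing arc form a tight ball.
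\item[(C2)] \cite{Gi91,Ho00} Convexity is an open condition. A surface with Legendrian boundary is convex if all its leaves are connections and none is retrograde. Any foliation divided by the dividing set can be realized by an isotopy in a given neighborhood of the surface. This also holds with parameters.
\item[(C3)] \cite{Gi00,BCHH} A slab foliated by convex disks is invariant up to isotopy. Suppose that all the disks but one are convex, and that the remaining one fails to be Morse--Smale only by a single retrograde connection. Then the slab is a bypass layer.
\item[(C4)] \cite{Ho02} On a convex sphere with connected dividing set there are two isotopy classes of attaching arcs, which are mirror images. From each side, the bypass move keeps the dividing set connected for exactly one of them, and the two sides select different classes. Such a \emph{trivial} bypass always exists, and its layer is invariant.
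\end{itemize}

\section{Degenerate disks}\label{sec:disks}

In a family with many parameters one cannot avoid disks whose characteristic foliations are very degenerate. The goal of this Section is to show that such a disk can be crossed with a bounded number of bypasses, provided that both of its sides are tight.

\subsection{Generic families}

\begin{definition}
A properly embedded disk $S$ with Legendrian boundary is \emph{regular} if there are singular points on $\partial S$ and all of them are non-degenerate sources or sinks. If the singular points of $S$ are isolated, its \emph{defect} is the number of degenerate singular points plus the number of connections between non-degenerate saddles. Otherwise the defect is infinite.
\end{definition}

\begin{lemma}\label{lem:generic}
Consider a smooth family of characteristic foliations of regular disks, parametrized by a manifold of dimension $d$. After a perturbation that is arbitrarily small in the Whitney topology and is supported away from the boundaries, every member has defect at most $d$.
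\end{lemma}

\begin{proof}
The divergence is non-zero at a singular point, so one component of the directing vector field vanishes along a smooth curve. If the point is not isolated, the other component vanishes to infinite order along this curve. That condition has infinite codimension, and jet transversality excludes it.

Now take $d+1$ distinct objects, each a degenerate singular point or a connection between non-degenerate saddles. The persistence of each is a condition of codimension at least one. For a connection it is the vanishing of the distance between two separatrices on a transversal. These conditions are independent. Indeed, the jets at the singular points can be varied separately, and each connection can be broken inside a flow box that misses the other objects. Countably many such local systems of equations cover all cases. By the transversality theorem, a generic $d$-parameter family satisfies none of them.
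\end{proof}

\subsection{Crossing a degenerate disk}

\begin{proposition}\label{prop:crossing}
Let $S\times(-1,1)$ be a contact manifold whose levels are regular disks. Suppose that $S=S\times\{0\}$ has defect at most $d$, and that $S\times(-1,0)$ and $S\times(0,1)$ are tight. Then every neighborhood of $S$ contains convex disks $S_-\subseteq S\times(-1,0)$ and $S_+\subseteq S\times(0,1)$, bounded by curves $\partial S\times\{t_\pm\}$, such that the slab between them is a stack of at most $32d^3+1$ bypass layers.
\end{proposition}

\begin{proof}
At a singular point the linear part has a non-zero eigenvalue. So the point is topologically a source, a sink, a saddle or a saddle-node. A saddle-node has index $0$, one open nodal sector and two hyperbolic sectors. The leaves bounding hyperbolic sectors are the \emph{separatrices}. At most two separatrices enter a given point, and at most two leave it. Every leaf that leaves a negative point or enters a positive point is a separatrix. Hence there are at most $2d$ retrograde connections.

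Near a flow box of $S$ there are coordinates $(s,w,\tau)$ in which $S=\{\tau=0\}$, the upper side is $\{\tau>0\}$, and the contact structure is $\ker(dw-\tau\,ds)$. To \emph{push by $\eps$} in the box means to replace $S$ by the graph $\tau=\eps\rho$, where $\rho\geq0$ is a bump function that is positive at the center. The new leaves satisfy $dw/ds=\eps\rho$. So the holonomy through the middle of the box is strictly monotone in $\eps$.

\emph{Step 1: $S$ has no closed leaf and no oriented cycle of connections.} Otherwise there is an embedded one, $c$. It lies in the interior of $S$. Push by a small $\eps\neq0$ in one box on each leaf of $c$. On the pushed disk, $c$ is weakly transverse to the foliation, and strictly so in the boxes. The sign of the crossing is determined by that of $\eps$.

We move $c$ off the singular points, keeping it weakly transverse. If two consecutive leaves of $c$ bound a hyperbolic sector, we follow a nearby leaf of that sector. Otherwise the point is a saddle-node and one of the two leaves lies in the open nodal sector. In that case we cross the nodal sector in the direction that has the correct sign, and go around the point through a hyperbolic sector. These detours can be arbitrarily small, so the boxes absorb the errors. A last perturbation gives a transverse unknot $c_\eps$.

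The disks bounded by $c_\eps$ and $c_{-\eps}$ contain the same singular points, apart from some of index $0$. The foliation exits one disk and enters the other. Therefore $c_\eps$ and $c_{-\eps}$ have opposite self-linking numbers. A small translation moves each of them, with its disk, into one of the two tight sides. This contradicts (C1).

\emph{Step 2: the two convex disks.} By Step 1 and the Poincar\'e--Bendixson theorem, every leaf of $S$ is a connection and the foliation has a Lyapunov function. It follows that every leaf of a nearby foliation is a connection, and lies close to a finite chain of connections of $S$. Here we also use that the divergence excludes small cycles near the singular points.

Choose disjoint boxes $W_1,\dots,W_u$, one on each retrograde connection, so $u\leq2d$. Let the ends of each box lie on regular levels of the Lyapunov function. Then a leaf of a nearby foliation crosses it at most once. For small $\eps\in\R^u$, let $S_\eps$ be obtained by pushing by $\eps_i$ in $W_i$. A chain from a negative point to a positive point contains a retrograde connection. So any retrograde connection of $S_\eps$ passes through the middle of some $W_i$. There are finitely many separatrices, and by monotonicity such a connection exists only for a null set of $\eps$.

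By (C2) we can therefore choose small $\eps^-$ and $\eps^+$, with $\eps_i^-<0<\eps_i^+$, such that $S_{\eps^-}$ and $S_{\eps^+}$ are convex. Translate the first slightly downwards and the second slightly upwards, through convex disks. This gives disks $S_-$ and $S_+$ in the two open sides. They are joined by a weakly monotone path of disks. It consists of the two translations and of $u$ stages, the $i$-th of which raises $\eps_i$ from $\eps_i^-$ to $\eps_i^+$.

\emph{Step 3: counting.} Make a much smaller perturbation of the contact structure, away from the boundary. Choose it so that each saddle-node splits into a non-degenerate saddle and a node, and every other singular point becomes non-degenerate of the same type. As in Lemma \ref{lem:generic}, we can also arrange that saddle connections occur along the path one at a time and transversally. By Gray's theorem, this amounts to moving all the disks very slightly. So $S_\pm$ remain in the open sides and the two translations remain convex.

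Consider an unstable separatrix of a negative saddle that is a retrograde connection at some moment. Suppose that this saddle comes from a non-degenerate point of $S$. Then the corresponding leaf of $S$ cannot end at a sink or in an open nodal sector, because the perturbed separatrix would then always end at a sink. So this leaf is an incoming separatrix of a saddle or a saddle-node. Thus each degenerate point of $S$ accounts for at most four of the separatrices under consideration: two that leave it and two that enter it. Each connection between non-degenerate saddles accounts for at most one. This gives at most $4d$ in all. In the same way, at most $4d$ stable separatrices of positive saddles are involved.

During the $i$-th stage the foliation changes only in $W_i$. By monotonicity, each pair of these separatrices is joined at most once in that stage. So the whole path has at most $2d\,(4d)^2$ retrograde connections. Adding a very small upward drift makes the disks disjoint and does not change this number. Now apply (C3).
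\end{proof}

\section{Complements of Legendrian arcs}\label{sec:arcs}

Here we prove Theorem \ref{thm:uniform}, an $h$-principle for handlebodies that is uniform in the twisting of the complementary handles.

\subsection{Twisted handlebodies}\label{subsec:setup}

The \emph{standard cylinder with $m$ turns} is $\D^2\times[0,1]$ with the contact structure
\[ \ker\big(\cos(2\pi mz)\,dx-\sin(2\pi mz)\,dy\big). \]
Its vertical segments are Legendrian. Its side is convex, and the dividing set consists of two helices. Its $l$-th \emph{turn} is the part where $l-1\leq mz\leq l$.

A \emph{skeleton} for $M$ consists of the following data.
\begin{itemize}
\item A compact submanifold $N\subseteq M$ of codimension $0$ that contains a neighborhood of $\partial M$, such that $H=\overline{M\setminus N}$ is a handlebody of positive genus.
\item A contact structure $\zeta$ near $N$, extending the boundary germ, for which $\partial H$ is convex.
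\item Disjoint standard cylinders $Z_1,\dots,Z_r\subseteq N$ with one turn, such that $Z_i\cap H$ is the side $A_i$ of $Z_i$.
\end{itemize}
For a tuple $\m=(m_1,\dots,m_r)$ of positive integers, let $\zeta_\m$ be obtained from $\zeta$ by giving $m_i$ turns to $Z_i$. The angle is adjusted near the ends of $Z_i$ so that the result is smooth. Put $|\m|=\sum m_i$, and write $H_\m$ for $H$ with the convex boundary germ defined by $\zeta_\m$. A plane field $\xi$ on $H_\m$ has an \emph{extension} $\widehat\xi=\xi\cup\zeta_\m$ to $M$.

\subsection{Stabilization and destabilization}

The first lemma is a variant of the Fuchs--Tabachnikov theorem \cite{FT}, whose parametric form is due to Casals and del Pino \cite{CdP}. Since our contact structure varies, we give a direct proof.

\begin{lemma}\label{lem:stabilize}
Suppose that $N$ is the union of an invariant collar of $\partial M$ and standard neighborhoods of disjoint Legendrian arcs that end on the dividing set, with one cylinder $Z_i$ around each arc. Then every compact family in $F(M,\eta)$ is homotopic to a family whose contact structures all restrict to the same $\zeta_\m$ near $N$.
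\end{lemma}

\begin{proof}
Let $\xi_k=\ker\alpha_k$ be the family. Since $\NS^2$ is simply connected, we may assume that $\eta=\zeta$ near the arcs. Let $a$ be one of them, and let $V\supseteq a$ be a strip tangent to $\zeta$ along $a$. The markings give homotopies from $TV$ to $\xi_k$ along $a$, constant near the ends.

A homotopy of the tangent planes of a surface can be approximated, near a $C^0$-small deformation of an arc in the surface, by the tangent planes of an isotopy. This holds relatively and with parameters \cite[Theorem 4.4.1]{EM}. So a family of isotopies, fixed near the ends, takes $a$ to arcs $a_k$ that lie on strips transverse to the Reeb fields of the $\alpha_k$. Use the Reeb flow and area-preserving coordinates on the strips. For some $\delta>0$, they identify a neighborhood of the relevant part of $a_k$ with
\[ \{\,0\leq q\leq1,\ |p|<\delta,\ |z-h_k(q)|<\delta\,\}\subseteq(\R^3,\ker(dz-p\,dq)). \]
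Here $a_k=\{p=0,\ z=h_k(q)\}$, and $h_k$ is constant near each end.

Divide $[0,1]$ into intervals on which every $h_k$ varies by less than $\delta/10$. Over the two halves of each interval, fix embedded Legendrian arcs $\Lambda_+$ and $\Lambda_-$ with $p=0$ near their ends. Choose them to be $C^0$-close and isotopic to straight segments in $\{p=0\}$ that rise and fall by $\delta/2$, respectively. Translate $\Lambda_+$ vertically so that it starts on $a_k$. Rescale $\Lambda_-$ by the contactomorphism $(q,p,z)\mapsto(q,\lambda p,\lambda z)$ and translate it, so that it runs from the end of $\Lambda_+$ back to $a_k$. This determines $\lambda\in[4/5,6/5]$, continuously in $k$. The pieces stay in the neighborhood above and lie over intervals with disjoint interiors. So they form a continuous family of embedded Legendrian arcs, isotopic as a family to $a$.

After further stabilizations, the contact framings of these arcs agree with those of the original arcs in some $\zeta_\m$. By isotopy extension and the Legendrian neighborhood theorem, we may then assume that $\xi_k=\zeta_\m$ near $\partial M$ and the arcs. Finally, a contact isotopy shrinks $(N,\zeta_\m)$ into any such neighborhood. Extend it to $M$ and pull back.
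\end{proof}

Let $\xi\in\C(H_\m)$. A bypass for $\partial H$ in $(H,\xi)$ is \emph{vertical} if its attaching arc is a vertical segment of some $A_i$, with midpoint in the $l$-th turn for some $5\leq l\leq m_i-5$. The pair $(i,l)$ is its \emph{position}. Positions $(i,l)$ and $(i',l')$ are \emph{distant} if $i\neq i'$ or $|l-l'|\geq5$. A given position is distant from all but at most nine positions.

\begin{lemma}\label{lem:destabilize}
Consider $s\geq1$ disjoint vertical bypasses at pairwise distant positions. The complement in $(H,\xi)$ of standard neighborhoods of the bypasses is a copy of $(H_{\m'},\xi')$, where $|\m'|=|\m|-s$ and $\widehat{\xi'}$ is isotopic to $\widehat\xi$.
\end{lemma}

\begin{proof}
An attaching arc spans one turn. So the arcs lie on disjoint segments of the cylinders, cut off by convex meridian disks with one dividing arc. Each segment is a tight ball. The bypass move replaces the two helices on its side by two helices with one turn fewer \cite{Ho00}. The dividing set of the boundary sphere stays connected, so by (C4) the enlarged segment is tight. By (C1) it is a standard segment with one turn fewer. An isotopy of $M$ takes each enlarged segment to the original one.
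\end{proof}

\subsection{Sweeps}\label{subsec:sweeps}

We make some choices that do not depend on $\m$. Take disjoint disks $D_1,\dots,D_g$ that cut $H$ into a ball $B$. Arrange that their boundaries meet the annuli $A_i$ in vertical segments, and that every $A_i$ is met. Next choose a simple closed curve $\gamma\subseteq\partial H\setminus\bigcup\partial D_j$ that meets the $A_i$ in vertical segments, such that
\begin{equation}\label{eq:gamma}
\text{every component of } A_i\setminus\textstyle\bigcup_j\partial D_j\text{ contains a segment of }\gamma.
\end{equation}
For instance, start with a small circle and push a finger along each of these components. We arrange that $\gamma$ and the $\partial D_j$ meet the dividing set, and do so transversally. By (C2), after changing $\partial H$ outside the $A_i$, each of these curves has an annular neighborhood ruled by parallel Legendrian curves.

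A \emph{sweep} is a diffeomorphism from $Q\times(0,1)$, where $Q$ is a disk, onto the union of the interior of $B$ and the open ruled annulus around $\gamma$. The curves $\partial Q\times\{t\}$ must be the rulings, and the levels must be regular. Regularity is achieved by tilting the disks slightly along their boundaries. In the same way we make the $D_j$ and their parallel copies regular. Put
\[ P=9\cdot2^{n+1}. \]

\begin{definition}
Fix $\xi\in\C(H_\m)$ and a sweep. An open interval $J\subseteq(0,1)$ is \emph{rich} if $Q\times J$ contains an overtwisted disk, or contains vertical bypasses at $P$ different positions. These bypasses need not be disjoint.
\end{definition}

Richness is witnessed by a compact subset of $Q\times J$. So it is preserved by small changes of $J$, of the sweep and of $\xi$.

\begin{proposition}\label{prop:poor}
There is a finite set $\Ex$ of homotopy classes of plane fields on $M$, depending only on $n$ and on the choices above, with the following property. Take any $\m$, any $\xi\in\C(H_\m)$, and any sweep, such that the levels and the disks $D_j$ have defect at most $n+1$. If $[\widehat\xi]\notin\Ex$, then there are $n+1$ disjoint rich intervals.
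\end{proposition}

The proof is given in Section \ref{sec:poor}.

\subsection{The uniform $h$-principle}

\begin{theorem}\label{thm:uniform}
Fix a skeleton and $n\geq0$, and let $\Ex$ be as in Proposition \ref{prop:poor}. Let $\m$ be arbitrary and let $j\leq n$. Then every family $\xi_k\in\C(H_\m)$, $k\in\NS^j$, with $[\widehat\xi_k]\notin\Ex$ admits a continuous family of disk systems in $H$. In particular, a plane field on $H_\m$ is $n$-flexible whenever the class of its extension is not in $\Ex$.
\end{theorem}

\begin{proof}
The last sentence follows from the previous one and Corollary \ref{cor:systems}(i). We argue by induction, and assume the theorem for all $\m'$ with $|\m'|<|\m|$. If $|\m|$ is minimal there are no vertical bypasses, and this assumption is not used.

Disk systems can be carried along homotopies, so we may perturb the family. By Lemma \ref{lem:generic} we may assume that it is smooth and that the disks $D_1,\dots,D_g$ have defect at most $n$. Apply the lemma also to the levels of a sweep, with parameter $(k,t)$. By Gray's theorem, a Whitney-small perturbation on $Q\times(0,1)$ can be realized by changing the sweep instead. So there are sweeps, depending smoothly on $k$, all of whose levels have defect at most $n+1$. By Proposition \ref{prop:poor}, every $\xi_k$ has $n+1$ disjoint rich intervals.

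These can be chosen continuously. Consider the numbers $t$ such that $(t,1)$ is rich and $(0,t)$ contains $n$ disjoint rich intervals. For each $k$ they form a non-empty interval, and the set of such pairs $(k,t)$ is open. A partition of unity selects a continuous function $t_n(k)$. Repeating this below $t_n$, we get continuous functions $0=t_0<t_1<\dots<t_{n+1}=1$ with every $(t_c,t_{c+1})$ rich. Call $Q\times(t_c,t_{c+1})$ the slab of \emph{color} $c$.

Let $K$ be the barycentric subdivision of a fine triangulation of $\NS^j$. Color the barycenter of a $c$-simplex with $c$. Adjacent vertices of $K$ have different colors, and each vertex has fewer than $2^{n+1}$ neighbors of smaller color. For a simplex $\sigma$ of $K$, let $\sigma^*$ be the closed dual cell. So $\sigma^*=\bigcap_{v\in\sigma}v^*$, and $\partial\sigma^*$ is the union of the cells $\tau^*$ with $\tau\supsetneq\sigma$.

If the triangulation is fine enough, then over each $v^*$ the slab of the color of $v$ contains either a continuous family of overtwisted disks, or continuous families of vertical bypasses at $P$ fixed positions. In the first case let $W_v$ be the family of disks. In the second case let $W_v$ be a family of standard neighborhoods, inside the slab, of one of the bypasses. Make these choices in order of increasing color. By the value of $P$, we can take the position of $W_v$ distant from those already chosen at neighboring vertices. Then over $\sigma^*$ the sets $W_v$, $v\in\sigma$, are pairwise disjoint, and the bypasses among them have pairwise distant positions.

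We now construct disk systems over $\sigma^*$ that avoid all the $W_v$ with $v\in\sigma$, by induction on $\dim\sigma^*$. They are already given over $\partial\sigma^*$. There are two cases.
\begin{itemize}
\item Some $W_v$ with $v\in\sigma$ is an overtwisted disk. A sufficiently close translate of it misses all the $W_{v'}$ with $v'\in\sigma$, and misses the disks given over $\partial\sigma^*$. Move all the weight to this translate across a collar of $\partial\sigma^*$.
\item All the $W_v$ with $v\in\sigma$ are neighborhoods of bypasses. Since $\sigma^*$ is contractible, Lemma \ref{lem:destabilize} and (C2) identify their complements with a family $\sigma^*\to\C(H_{\m'})$, where $|\m'|<|\m|$. The extensions of these structures are isotopic to the $\widehat\xi_k$. So their class on $H_{\m'}$ is $n$-flexible, and Corollary \ref{cor:systems}(ii) extends the disk systems over $\sigma^*$.
\end{itemize}
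The dual cells cover $\NS^j$, and the proof is complete.
\end{proof}

\section{Contact structures with few bypasses}\label{sec:poor}

This Section contains the proof of Proposition \ref{prop:poor}. We show that, in the absence of rich intervals, almost all of $H$ consists of standard cylinders.

\subsection{Meanders}

Let $\Gamma$ be the connected dividing set on the boundary of a tight ball, and let $R_\pm$ be the disks that it bounds. Let $\gamma$ be a Legendrian simple closed curve on this sphere, meeting $\Gamma$ transversally in $q>2$ points. For $x\in\gamma\cap\Gamma$, let $\iota_\pm x$ be the other end of the arc of $\gamma\cap R_\pm$ that starts at $x$. The maps $\iota_\pm$ are involutions without fixed points.

The segment of $\gamma$ through $\iota_+x$, $x$, $\iota_-x$ is an attaching arc. Its class in (C4) is determined by the cyclic order of these points on $\Gamma$. Call $x$ \emph{bad} if the arc is trivial from the inside, and \emph{good} otherwise. Thus every bad point gives a bypass in the ball. Orient $\Gamma$ so that $x$ is good exactly when $(x,\iota_+x,\iota_-x)$ is positively ordered, and label the points by $\Z/q$ along $\Gamma$.

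\begin{lemma}\label{lem:meander}
For every $c$ there is a constant $C$ with the following property. If at most $c$ points are bad, then all but at most $C$ points lie in a union of at most $C$ disjoint annuli. Each annulus contains only good points, meets $\gamma$ in at most $c$ spanning arcs, and meets $\Gamma$ in two arcs that spiral across these from one boundary component to the other.
\end{lemma}

\begin{proof}
The arcs of $\gamma$ cut $R_+$ into regions, which are the vertices of a tree. A leaf of the tree is a bigon with corners $x$ and $\iota_+x=x+1$. Its two corners have opposite cyclic orders, so one of them is bad. Hence the tree has at most $c$ leaves, and the valences greater than two add up to at most $3c$. The same holds for $R_-$.

Remove from $\Gamma$ the bad points, and the segments $(x,x+1)$ that border a region of valence greater than two. At most $7c$ intervals remain. Each segment between two points of such an interval $\Lambda$ borders a quadrilateral on both sides. So $\iota_\pm(x+1)=\iota_\pm x-1$ on $\Lambda$, and the number $\ell=\iota_-x-\iota_+x\in\{1,\dots,q-1\}$ is constant on $\Lambda$.

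Write $[x,y]$ for the indicator function of the positively oriented arc of $\Gamma$ from $x$ to $y$. Away from the points we have $[x,y]+[y,x]=1$. Therefore $\sum_x[x,\iota_+x]=q/2=\sum_x[x,\iota_-x]$. Subtracting gives
\[ \sum_{x\text{ good}}[\iota_+x,\iota_-x]\;=\;\sum_{x\text{ bad}}[\iota_-x,\iota_+x]\;\leq\;c. \]
If $\Lambda$ has $s$ points, it contributes $s$ consecutive translates of an arc of length $\ell$ to the left side. These cover some segment $\min(s,\ell)$ times. So $s>c$ implies $\ell\leq c$.

Now let $\Lambda$ have many more than $c$ points. The intervals $\iota_+\Lambda$ and $\iota_-\Lambda$ differ by a shift of $\ell\leq c$. They are disjoint from $\Lambda$, because $\Lambda$ borders no bigon. Put $\Lambda'=\iota_+\Lambda\cap\iota_-\Lambda$. Apart from their ends, the two strips of quadrilaterals along $\Lambda$ are both bounded by $\Lambda$ and $\Lambda'$. So they form an annulus, in which $\gamma$ has $\ell$ spanning arcs. The points of $\Lambda'$ are good as well, and the interval containing $\Lambda'$ gives the same annulus up to its ends. Take one annulus for each such pair of intervals. The number of omitted points is bounded in terms of $c$.
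\end{proof}

\subsection{Proof of Proposition \ref{prop:poor}}

Suppose that there are not $n+1$ disjoint rich intervals. We show that $\widehat\xi$ lies in one of finitely many homotopy classes. The word \emph{bounded} means bounded in terms of $n$ and the choices of \S\ref{subsec:setup} and \S\ref{subsec:sweeps}, independently of $\m$, $\xi$ and the sweep.

\emph{Step 1: a decomposition.} Put $\tau_0=0$, and let $\tau_{i+1}$ be the supremum of the $t\leq1$ for which $(\tau_i,t)$ is not rich. Recall that richness has compact witnesses. It follows that $(\tau_i,\tau_{i+1})$ is not rich. It also follows that $\tau_{i+1}>\tau_i$ as long as $\tau_i<1$, since otherwise infinitely many disjoint rich intervals would accumulate at $\tau_i$. Finally, if $\tau_i<1$ there are $i$ disjoint rich intervals, which we find by choosing witnesses from the top down. So we obtain
\[ 0=\tau_0<\tau_1<\dots<\tau_e=1,\qquad e\leq n+1. \]

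Each $Q\times(\tau_{i-1},\tau_i)$ is tight. Hence the levels $Q\times\{\tau_i\}$ with $0<i<e$, and the disks $D_j$, have neighborhoods that are tight on both sides. Apply Proposition \ref{prop:crossing} to all of them. We obtain a bounded number of disjoint convex disks, each bounded by a ruling parallel to $\gamma$ or to some $\partial D_j$. They cut $H$ into bypass layers and tight balls $B_1,\dots,B_e$. The interior of $B_i$ lies in $Q\times(\tau_{i-1},\tau_i)$, and $\partial B_i$ contains a ruling $\gamma_i$ parallel to $\gamma$. The disks cut the annuli $A_1,\dots,A_r$ into vertical \emph{strips}. By \eqref{eq:gamma}, every strip in $\partial B_i$ contains a segment of $\gamma_i$.

Round the edges of $\partial B_i$. The number of bad points of $\gamma_i$ is bounded. Indeed, boundedly many points lie outside the cylinders or near their ends. Every other bad point gives a vertical bypass in $Q\times(\tau_{i-1},\tau_i)$. These bypasses occupy fewer than $P$ positions, and each position accounts for boundedly many points.

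\emph{Step 2: bands and spirals.} A \emph{band} in one of the disks is a rectangle filled by consecutive parallel dividing arcs, each of whose two ends lies in one vertical segment of the boundary.

Consider a disk adjacent to $B_i$. It has no closed dividing curves. Take an outermost dividing arc with endpoints in a cylinder, away from the ends of that cylinder. It continues across the adjacent strip to $\gamma_i$, and forms a bigon with it. Every bigon has a bad corner, so the disk has boundedly many outermost arcs. Therefore its arcs form boundedly many parallel classes. A bypass move affects at most three dividing curves. So on every disk of the decomposition, all but boundedly many dividing curves lie in boundedly many bands.

Rule each band by segments transverse to its arcs, and each strip by vertical segments. A \emph{spiral} on the boundary of a piece of the decomposition is a ruled annulus with two properties. It is a cyclic union of rectangles taken from bands and strips. Also, its dividing set consists of two helices that wind as on the side of a standard cylinder. We claim that, on the boundary of each piece, all but boundedly many of the dividing arcs of the disks and strips lie in boundedly many disjoint spirals, each made of boundedly many rectangles.

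A bypass layer is invariant over any part of a band that misses the attaching arc. The product of such a part with an interval is a standard cylinder, with square base. This proves the claim for layers.

For $B_i$, apply Lemma \ref{lem:meander} to $\gamma_i$. Only boundedly many of the quadrilaterals in its proof are not contained in the union of the bands and the strips. Cut the annuli so as to omit the turns through them. Every strip contains a segment of $\gamma_i$, so each remaining annulus is made of boundedly many rectangles. There are two ways in which a pair of helices can wind relative to the ruling. For one all points are good, and for the other all are bad. On a standard cylinder the vertical attaching arcs are trivial from the outside, as in Lemma \ref{lem:destabilize}. By (C4) their midpoints are good. So our annuli wind in the standard way, and the claim follows.

\emph{Step 3: prisms.} By (C2) we may assume that the rulings of the bands are Legendrian, as on the side of a standard cylinder. After shortening the spirals by a bounded number of turns, we claim that they are the sides of disjoint standard cylinders in their pieces. We call these \emph{prisms}.

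This is clear in a layer. On $\partial B_i$, each spiral has the characteristic foliation of the side of a standard cylinder. Glue in such a cylinder abstractly, and cut it off near its two ends by convex disks with one dividing arc. What remains of $B_i$ is a union of balls, and the dividing set of each is connected. Fill these with tight structures. By (C1) the result is tight, so it is isotopic to $\xi|_{B_i}$ relative to the boundary. This proves the claim.

The vertical segments of the prisms and of the cylinders $Z_i$ now define a Legendrian line field $X$ on their union. It is tangent to the rulings.

\emph{Step 4: finitely many patterns.} Subdivide the bands and discard boundedly many arcs from them, so that each band lies in one spiral of each of the two adjacent pieces. The number of bands stays bounded. Call a turn of $Z_i$ \emph{special} if it is the first or the last one, or if it contains an endpoint of a dividing arc of a disk that is not an interior arc of a band. There are boundedly many special turns. A \emph{zone} is a maximal sequence of consecutive turns that are not special, and its \emph{length} is the number of these turns.

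The \emph{pattern} of the decomposition records, up to isotopy, the disks, the positions of the bands and of their ends, the remaining dividing curves, and the attaching arcs of the layers. It forgets the lengths of the zones, and with them the numbers of arcs in the bands. These data have bounded size and lie on disks, so there are finitely many patterns. The pattern and the lengths of the zones determine $\m$ and all the dividing sets. By (C1) and (C2) they determine $\widehat\xi$ up to isotopy.

\emph{Step 5: Lutz modifications.} Suppose that infinitely many homotopy classes occur. Choose a sequence of structures with pairwise non-homotopic extensions. After passing to a subsequence, they have the same pattern, and the length of each zone has constant parity and either is constant or tends to infinity. So we find two of them, $\xi$ and $\xi'$, whose zone lengths satisfy
\[ \ell'_z=\ell_z+2w_z,\qquad w_z\in\Z_{\geq0}, \]
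with $w_z=0$ unless $\ell_z\geq10$. The two ends of a band contain the same number of endpoints, both for $\xi$ and for $\xi'$. Hence the sums of the $w_z$ over the zones at its two ends are equal.

We build a closed surface $T$ in $(M,\widehat\xi)$, transverse to $X$. In the middle of each zone $z$ take $w_z$ horizontal disks $\D^2\times\{\mathrm{pt}\}$. Their boundaries meet the two ends of each band in equally many points. Join these points in order, by disjoint arcs in the band transverse to the ruling. In each spiral we now have a closed $1$-manifold transverse to the ruling, that is, a union of parallel core curves. Fill these with disjoint disks in the prism, transverse to $X$. This gives $T$.

Let $T'$ be the boundary of a thin neighborhood of $T$ that is fibered by segments of $X$. It is two-sided and crosses the zone $z$ exactly $2w_z$ times. In a product neighborhood of $T'$, insert one extra full turn of the contact planes around $X$. This is the Lutz modification of \cite[\S1.4]{CGH}. It adds $2w_z$ turns to each zone, adds parallel arcs to the bands, and replaces each prism by a longer one. So the balls $B_i$ remain tight, by (C1), and the layers remain bypass layers with the same attaching arcs. The result has the pattern and the lengths of $\xi'$. By Step 4 it is isotopic to $\widehat{\xi'}$.

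On the other hand, the modification preserves the homotopy class of the plane field. Near $T'$ the line field $X$ can be oriented, and both normal vector fields are orthogonal to it. Tilting them towards $X$, and cutting off this tilt where they already agree, makes them equal. So $\widehat\xi$ and $\widehat{\xi'}$ are homotopic, which is a contradiction. \qed

\section{The $h$-principle with finitely many exceptions}\label{sec:proofs}

We can now deduce the main results.

\begin{proof}[Proof of Theorem \ref{thm:main}]
Suppose first that $\partial M\neq\emptyset$. Choose disjoint properly embedded arcs, with ends on the dividing set, whose complement is a handlebody of positive genus. For instance, take the cocores of the $2$-handles in a suitable handle decomposition without $3$-handles, and slide their ends. Extend the boundary germ along the arcs so that they are Legendrian. This gives a skeleton as in Lemma \ref{lem:stabilize}. Let $\Ex$ be the finite set in Theorem \ref{thm:uniform}, and suppose that $[\eta]\notin\Ex$.

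The space $F(M,\eta)$ is non-empty by Proposition \ref{prop:taylor}. Consider a map $\NS^j\to F(M,\eta)$ with $j\leq n$. By Lemma \ref{lem:stabilize} we may assume that its contact structures are extensions of structures on one $H_\m$. By Theorem \ref{thm:uniform} they admit a continuous family of disk systems. By Corollary \ref{cor:systems}(i) the map is null-homotopic. So $\eta$ is $n$-flexible.

If $M$ is closed, let $M^\circ$ be the complement of a Darboux ball with convex boundary, centered at a point $p$. Both $\C(M)$ and $\FC(M)$ fiber over the sphere of co-oriented planes at $p$. The fibers are weakly equivalent to $\C(M^\circ)$ and $\FC(M^\circ)$, the first by Darboux's theorem with parameters. So $M$ and $M^\circ$ have the same homotopy classes of plane fields, and $F(M,\eta)\simeq F(M^\circ,\eta)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:cont}]
Let $\Diff(M)$ be the group of orientation-preserving diffeomorphisms. By Gray's theorem, $\Cont(M,\xi)$ is the homotopy fiber of the orbit map $\Diff(M)\to\C(M)$. The group $\FCont(M,\xi)$ is weakly equivalent to the homotopy fiber of the composite $\Diff(M)\to\FC(M)$. So there is a fiber sequence
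\[ \Cont(M,\xi)\longrightarrow\FCont(M,\xi)\longrightarrow F(M,\xi). \]
The conclusion therefore holds whenever $\xi$ is $(n+1)$-flexible. By Theorem \ref{thm:main} this excludes finitely many homotopy classes. Each of them contains one isotopy class of overtwisted structures \cite{El89}.
\end{proof}

\section{Applications}\label{sec:applications}

It remains to prove the two corollaries of the Introduction.

\subsection{Proof of Corollary \ref{cor:disks}}

Fix an interior point $p$ and an oriented basis of $\xi_p$. Let $\C_p$ and $\FC_p$ be the spaces of contact structures and of plane fields that equal $\xi_p$ at $p$. Let $Y$ be the space of pairs formed by a structure in $\C_p$ and an overtwisted disk for it, whose derivative at the center is the given basis.

The space $Y$ fibers over the contractible space of smooth germs of embeddings with this derivative. The fiber is $\C(M,\rel\Delta)$ for an overtwisted disk $\Delta$. By Theorem \ref{thm:eliashberg}, the composite $Y\to\C_p\to\FC_p$ is a weak homotopy equivalence. The second map has homotopy fiber $F(M,\xi)$. So the fiber of $Y\to\C_p$ over $\xi$ is weakly equivalent to the loop space $\Omega F(M,\xi)$. This is also the fiber of the fibration $\Emb^{\OT}(\D^2,(M,\xi))\to\CFr(M,\xi)$. It is $n$-connected when $\xi$ is $(n+1)$-flexible, and Theorem \ref{thm:main} applies. \qed

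\subsection{Proof of Corollary \ref{cor:legendrian}}

Equip a tubular neighborhood of $L$ with a standard contact structure in which $L$ is Legendrian and has the given framing. Choose a standard cylinder with one turn around each component. Away from these cylinders, attach standard neighborhoods of Legendrian arcs, each with its own cylinder, so as to obtain a skeleton for $M$. Varying the turns along $L$ gives all the framings allowed in the statement. Let $\Ex$ be the finite set of Theorem \ref{thm:uniform} for this skeleton and the integer $n+1$. Enlarge it by the classes on $M$ that are not $(n+1)$-flexible, and suppose that $[\xi]\notin\Ex$.

Fix an allowed framing, and let $M_L$ be the complement of a smaller standard neighborhood of $L$. Let $\eta'$ be any plane field on $M_L$ whose extension to $M$ is homotopic to $\xi$. Apply Lemma \ref{lem:stabilize} to $M_L$, then Theorem \ref{thm:uniform} and Corollary \ref{cor:systems}(i). As in the proof of Theorem \ref{thm:main}, it follows that $F(M_L,\eta')$ is $(n+1)$-connected.

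Legendrian and formal Legendrian embeddings both map to the space of smooth framed embeddings. By the neighborhood theorem and Gray's theorem, the homotopy fibers over our framed link are the homotopy fibers over $\xi$ of
\[ \C(M_L)\to\C(M)\qquad\text{and}\qquad\FC(M_L)\to\FC(M), \]
respectively. So every homotopy fiber of $\mathcal{L}_{\leq}(L,\xi)\hookrightarrow\mathcal{FL}_{\leq}(L,\xi)$ is a homotopy fiber of a map $F(M_L,\eta')\to F(M,\xi)$. Both of these spaces are $(n+1)$-connected, so the fiber is $n$-connected. \qed

\end{document}
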